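\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Nh}{\mathcal{N}}
\newcommand{\Kh}{\mathcal{K}}
\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\dr}{\operatorname{dr}}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\newcounter{para}[section]
\renewcommand{\thepara}{\arabic{section}.\arabic{para}}
\newcommand{\no}{\par\bigskip\noindent\refstepcounter{para}\thepara\ }
\newenvironment{stm}[1]{\textsc{#1:}\ \itshape}{\par\smallskip}
\newenvironment{pf}{\par\noindent\textsc{Proof:}\ }{\mbox{}\hfill$\Box$\par}

\begin{document}

\title{Decomposition Rank and $W^*$-Quasidiagonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

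\begin{abstract}
Kirchberg and Winter proved that a separable $C^*$-algebra of finite decomposition rank is strongly quasidiagonal. We show that it has a strictly stronger property, $W^*$-quasidiagonality, and we prove a sharp converse: the decomposition rank of a separable $W^*$-quasidiagonal $C^*$-algebra equals its nuclear dimension. In particular, the two dimensions agree whenever the decomposition rank is finite. They also agree for approximately subhomogeneous algebras and for strongly quasidiagonal algebras of type I.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The completely positive approximations of a nuclear $C^*$-algebra $A$ give rise to two covering dimensions, the decomposition rank $\dr A$ of \cite{KW} and the nuclear dimension $\dn A$ of \cite{WZ2}. The definitions differ only in a contractivity requirement, and $\dn A\le\dr A$. This requirement has strong consequences: by \cite{KW}, Theorem 4.4, every representation of a separable $C^*$-algebra of finite decomposition rank is quasidiagonal. One would like to know exactly how much quasidiagonality is involved, and whether the two dimensions differ in any other way.

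Finite decomposition rank also forces all tracial states to be quasidiagonal (\cite{BBSTWW}, Proposition 8.5). For simple algebras this leads to a complete answer. If $A$ is simple and stably finite, $\dn A<\infty$, and all tracial states on hereditary subalgebras of $A\otimes\Kh$ are quasidiagonal, then $\dr A=\dn A\le1$ (\cite{CETWW}, \cite{CE}). A recent preprint of Lin \cite{Li} removes the hypothesis on traces. The two dimensions also agree for subhomogeneous algebras, by the formula of \cite{Wi}. Without simplicity, the preprint \cite{OA} shows that $\dn(A\otimes\Zh)\le1$ for all separable nuclear $A$, while $\dr(A\otimes\Zh)\le2$ for approximately subhomogeneous $A$ by \cite{ENST}. To our knowledge, neither a characterization of finite decomposition rank nor any bound for a finite $\dr A$ in terms of $\dn A$ was available in general.

Below we call $A$ $W^*$-quasidiagonal if every representation $\pi$ can be quasidiagonalized by finite-dimensional subalgebras of $\pi(A)''$. Our main result, Theorem \ref{main}, says that for every separable $C^*$-algebra $A$
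\[
\dr A=\begin{cases}\dn A&\text{if $A$ is $W^*$-quasidiagonal,}\\ \infty&\text{otherwise.}\end{cases}
\]
Neither simplicity, $\Zh$-stability nor the UCT is assumed. For type I algebras, $W^*$-quasidiagonality is the same as strong quasidiagonality, so there we obtain an exact converse to the theorem of Kirchberg and Winter. In general it is strictly stronger, even if the nuclear dimension is finite and all tracial states are quasidiagonal; see Section 7.

Several ingredients have precursors. The definition is modelled on Popa's local approximation property \cite{Po}, and its convex form is akin to the approximations of \cite{HKW} and \cite{BCW}. The comparison result in Section 4 is a nonsimple relative of property (SI) of Matui and Sato \cite{MS}, and of the comparison of central sequences in \cite{RT}. Commuting copies of algebras of central sequences are used much as in \cite{KR}. The idea of saving a colour by merging pieces of two different approximations appears in \cite{BW}. Apart from basic facts from \cite{KW}, \cite{WZ1} and \cite{WZ2}, the proof of the main result is self-contained.

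\section{$W^*$-quasidiagonality}

In this section we introduce our quasidiagonality condition and express it inside the $C^*$-algebra.

\no\label{conv}
A completely positive (c.p.) map $\ph$ has order zero if it preserves orthogonality. If its domain is unital, then $\ph=\ph(1)\pi(\,\cdot\,)$ for a supporting $*$-homomorphism $\pi$ which takes values in the bidual and commutes with $\ph(1)$. In particular $\ph(x)\ph(y)=\ph(1)\ph(xy)$, and $\ker\ph$ is an ideal. For continuous $f\ge0$ with $f(0)=0$, the map $f(\ph):=f(\ph(1))\pi(\,\cdot\,)$ has order zero and takes values in the original codomain. See \cite{WZ1}.

We use three facts about contractive (c.p.c.) order zero maps on a finite-dimensional $C^*$-algebra $F$; they are \cite{KW}, 2.4, 2.6 and 3.8.
\begin{itemize}
\item[(O1)] They lift along quotient maps.
\item[(O2)] For fixed $F$, a c.p.c.\ map which is approximately of order zero is close to a c.p.c.\ order zero map.
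\item[(O3)] If $\ph:F\to B$ is such a map, $h\in B$ is a positive contraction and $\|\ph(1)-\ph(1)h\|$ is small, then $\ph$ is close to such a map into $\overline{hBh}$. The estimate is independent of $F$ and $B$.
\end{itemize}

By definition, $\dn A\le n$ if $\mathrm{id}_A$ is a point-norm limit of maps $\sum_{j=0}^n\ph_j\psi_j$, where the $F_j$ are finite-dimensional, $\psi_j:A\to F_j$ is c.p.c., and $\ph_j:F_j\to A$ is c.p.c.\ of order zero. We refer to the indices $j$ as colours. One has $\dr A\le n$ if, in addition, $\sum_j\ph_j$ can be chosen contractive. Both dimensions are unchanged by unitization, and both vanish exactly on $AF$ algebras (\cite{KW}, \cite{WZ2}).

We write $\langle b\rangle$ for the closed ideal generated by $b$. We write $b\lhd b'$ if $b,b'$ are positive contractions with $bb'=b$.

\no\label{def}
\begin{stm}{Definition}
A nondegenerate representation $\pi$ of $A$ is $W^*$-quasidiagonal if the following holds. For every finite set $X\subset A$, every finite set $\Xi$ of vectors and every $\eps>0$, there is a finite-dimensional $C^*$-algebra $F\subset\pi(A)''$, with unit $p$, such that
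\begin{itemize}
\item[(1)] $\|p\xi-\xi\|<\eps$ for $\xi\in\Xi$;
\item[(2)] for each $a\in X$ there is $y\in F$ with $\|y\|\le\|a\|$, $\|p\pi(a)-y\|<\eps$ and $\|\pi(a)p-y\|<\eps$.
\end{itemize}
$A$ is $W^*$-quasidiagonal if all its nondegenerate representations are.
\end{stm}

\no\label{rem}
\textsc{Remarks:} (i) The projection $q\le p$ onto the span of $F\Xi$ has finite rank and commutes with $F$. Hence $\|[q,\pi(a)]\|<2\eps$ and $\|q\xi-\xi\|<\eps$. So $W^*$-quasidiagonal algebras are strongly quasidiagonal.

(ii) The condition depends only on the quasi-equivalence class of $\pi$. For irreducible $\pi$ it is equivalent to quasidiagonality, since one may take $F=p\mathcal B(\mathcal H)p$.

(iii) $W^*$-quasidiagonality passes to quotients, to ideals and to the unitization, by the usual description of their representations.

\no\label{local}
\begin{stm}{Definition}
An element $g\in A$ is $(X,\eps)$-matricial if $g=\ph(1)$ for a c.p.c.\ order zero map $\ph:F\to A$, with $F$ finite-dimensional, such that for each $a\in X$ there is $y\in F$ with $\|y\|\le\|a\|$, $\|ga-\ph(y)\|<\eps$ and $\|ag-\ph(y)\|<\eps$.
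\end{stm}

\no\label{convex}
\begin{stm}{Proposition}
For a separable unital $C^*$-algebra $A$ the following are equivalent:
\begin{itemize}
\item[(i)] $A$ is $W^*$-quasidiagonal.
\item[(ii)] Every factor representation of $A$ is $W^*$-quasidiagonal.
\item[(iii)] For every state $\omega$ and all $(X,\eps)$, there is an $(X,\eps)$-matricial $g$ with $\omega(g)>1-\eps$.
\item[(iv)] For all $(X,\eps)$, some convex combination of $(X,\eps)$-matricial elements dominates $1-\eps$.
\end{itemize}
\end{stm}

\begin{pf}
The Hahn--Banach theorem gives (iii) $\Leftrightarrow$ (iv), and (i) $\Rightarrow$ (ii) is trivial.

Let $g=\ph(1)$ be $(X,\eps)$-matricial and let $\pi$ be a representation. Put $p=\chi_{[1/2,1]}(\pi(g))$, so that $p\ge2\pi(g)-1$. Cutting the supporting $*$-homomorphism of $\pi\ph$ by $p$ gives a finite-dimensional subalgebra of $\pi(A)''$ which satisfies \ref{def}(2) with $2\eps$. Taking for $\omega$ an average of vector states, we obtain (iii) $\Rightarrow$ (i).

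Next we show that a state $\omega$ satisfies (iii) as soon as $\pi_\omega$ satisfies \ref{def} with $\Xi$ consisting of the cyclic vector. Take $F\subset\pi_\omega(A)''$ as in \ref{def}(2) with $\omega(p)>1-\eps$. Let $C$ be the $C^*$-algebra of bounded sequences $(b_k)$ in $A$ for which $\pi_\omega(b_k)$ converges $*$-strongly. The limit map $C\to\pi_\omega(A)''$ is onto by Kaplansky's theorem. Lift the inclusion of $F$ to a c.p.c.\ order zero map $\Phi:F\to C$, and let $(e_i)$ be a quasicentral approximate unit for the kernel of the limit map. The lifts $\Phi_i=(1-e_i)\Phi(\,\cdot\,)(1-e_i)$ are asymptotically of order zero, and
\[
\limsup_i\|\Phi_i(1)a-\Phi_i(y)\|=\|p\pi_\omega(a)-y\|<\eps ,
\]
with a similar estimate on the other side. Apply (O2) to $\Phi_i$ for large $i$ and evaluate at a late coordinate. This gives the required $g$.

Finally assume (ii), so that all factor states satisfy (iii). Let $\mu$ be the central measure of a state $\omega$; it is concentrated on the factor states. The set of $(X,\eps)$-matricial elements is separable. Hence it contains $g_1,\dots,g_m$ for which there are disjoint Borel sets $E_k$, of total measure greater than $1-\eps$, with $\omega'(g_k)>1-\eps$ for $\omega'\in E_k$. Let $z_k\in\pi_\omega(A)''$ be the central projection belonging to $E_k$, and let $F_k$ be the algebra obtained from $g_k$ as above. Then $\bigoplus z_kF_k$ satisfies \ref{def}(2) with $2\eps$, and its unit $p$ has $\omega(p)\ge(1-\eps)(1-2\eps)$. By the preceding paragraph, $\omega$ satisfies (iii).
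\end{pf}

\section{Order zero maps and matricial elements}

We now pass to sequence algebras, where the relations of \ref{local} become exact. The main point is Lemma \ref{merge}: two pieces of an approximation which live at very different scales need only one colour. From here until the end of Section 5, $A$ is separable and unital.

\no\label{lift}
For a sequence of $C^*$-algebras $B_\nu$ put $\mathbf B=\prod B_\nu/\bigoplus B_\nu$. For the constant sequence $A$ we write $A_\infty$, and we regard $A$ as a subalgebra of $A_\infty$. The letter $\F$ always refers to a sequence of finite-dimensional algebras $F_\nu$. A c.p.\ map between such algebras is \emph{internal} if it is induced by a bounded sequence of c.p.\ maps.

\smallskip\noindent
\begin{stm}{Lemma}
Let the $B_\nu$ be unital. Every internal c.p.c.\ order zero map $\ph:\F\to\mathbf B$ is induced by c.p.c.\ order zero maps.
\end{stm}

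\begin{pf}
Choose c.p.c.\ representatives. By Choi's theorem they have the form $\ph_\nu=v_\nu^*\sigma_\nu(\,\cdot\,)v_\nu$, with a unital $*$-homomorphism $\sigma_\nu:F_\nu\to M_{N_\nu}$ and a column $v_\nu$ over $B_\nu$. Dropping the index means passing to the quotient. Put $g=\ph(1)=v^*v$ and $s=vv^*$.

The identity $\ph(x)\ph(y)=g\ph(xy)$ shows that $z=\sigma(x)vg-v\ph(x)$ satisfies $z^*z=0$. Multiplying by $v^*$ gives $\sigma(x)s^2=s\sigma(x)s$. Taking adjoints, we see that $s^2$, and hence $s$, commutes with $\sigma(\F)$. So the average $t_\nu$ of $s_\nu$ over the unitary group of $\sigma_\nu(F_\nu)$ satisfies $\|t_\nu-s_\nu\|\to0$.

The maps $t_\nu\sigma_\nu$ have order zero. By (O3), with $h=s_\nu^{1/\nu}$, they are asymptotically equal in norm to order zero maps into the hereditary subalgebra generated by $s_\nu$. The polar decomposition of $v_\nu$ identifies this algebra with a subalgebra of $B_\nu$, and carries $s_\nu^{1/2}\sigma_\nu(x)s_\nu^{1/2}$ to $\ph_\nu(x)$.
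\end{pf}

\no\label{chart}
A \emph{chart} is an internal order zero map $\ph:\F\to A_\infty$. We put
\[
\Nh(\ph)=\{b\in A_\infty\mid b\ph(1)=\ph(1)b\in\ph(\F)\}.
\]
Choose order zero representatives $\ph_\nu$, and discard the simple summands on which they vanish. For a simple summand $M$ of $F_\nu$ let $\lambda_M=\|\ph_\nu(1_M)\|$. The assignment $\ph_\nu(x)\mapsto\lambda_Mx_M$ defines a representation of $C^*(1,\ph_\nu(F_\nu))$, which extends to a unital c.p.\ map $A\to M$. These maps give an internal unital c.p.\ map $\psi:A_\infty\to\F$, and the $\lambda_M$ give a central element $\lambda\in\F$, such that
\[
\|\ph(x)\|=\|\lambda x\|,\qquad\psi(\ph(x)b)=\lambda x\psi(b)\qquad(x\in\F,\ b\in A_\infty).
\]
We call $\psi$ the map \emph{associated} with $\ph$.

If $\ph(1)b=\ph(y)$, then $\lambda\psi(b)=\lambda y$, so $\ph(1)b=\ph\psi(b)$. Multiplying by $\ph(x)$ and cancelling $\ph(1)$, we obtain
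\begin{equation}\label{bimod}
\ph(x)b=\ph(x\psi(b)),\qquad b\ph(x)=\ph(\psi(b)x)\qquad(x\in\F,\ b\in\Nh(\ph)).
\end{equation}
It follows that $\Nh(\ph)$ is a unital $C^*$-algebra, on which $\psi$ is multiplicative modulo $\ker\ph$. The identities (\ref{bimod}) persist if $\ph$ is replaced by $f(\ph)$. If $z\ge0$ commutes with $\ph(\F)$, then $z\ph$ is a chart and $\Nh(\ph)\subset\Nh(z\ph)$.

\no\label{mat}
\begin{stm}{Definition}
An element $g\in A_\infty$ is matricial if $g=\ph(1)$ for a chart with $A\subset\Nh(\ph)$. We then call $\ph$ a chart for $g$. If $\ph$ can be chosen with $S\subset\Nh(\ph)$ as well, we say that $g$ is beyond the set $S\subset A_\infty$.
\end{stm}

Matricial elements lie in $A_\infty\cap A'$. Orthogonal sums of matricial elements are matricial. So is $zg$, if $z\ge0$ commutes with the image of a chart for $g$.

A contraction is matricial iff it has a representing sequence which, for each $(X,\eps)$, is eventually $(X,\eps)$-matricial. So the usual \emph{diagonal argument} applies. Suppose that for every $(X,\eps)$ we have a tuple in $A_\infty$, of fixed length and bounded norm, whose specified entries are matricial. Suppose also that, up to $\eps$, it commutes with $X$ and satisfies finitely many fixed polynomial relations and inequalities. Then there is such a tuple in $A_\infty\cap A'$ which satisfies them exactly. In the same way one sees that the set of matricial elements is closed. It is therefore invariant under continuous functions $f\ge0$ with $f(0)=0$.

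\no\label{copies}
Call $S\subset A_\infty$ \emph{small} if there are finite sets $X_\nu\subset A$ such that every element of $S$ has a representative $(s_\nu)$ with $\dist(s_\nu,X_\nu)\to0$. Separable sets are small. The image of a chart is small: take a $1/\nu$-net in the image under $\ph_\nu$ of the ball of radius $\nu$. Finitely many small sets generate a small $C^*$-algebra: add to $X_\nu$ the values on it of the first $\nu$ rational $*$-polynomials.

Let $S$ be small, and let $D\subset A_\infty\cap A'$ be a separable unital $C^*$-algebra with finitely many distinguished matricial elements. Each strictly increasing $r:\N\to\N$ induces a unital endomorphism $(x_\nu)\mapsto(x_{r(\nu)})$ of $A_\infty$, which fixes $A$ and takes charts to charts. If $r$ grows fast enough relative to the sets $X_\nu$, then the image of $D$ commutes with $S$, and the images of the distinguished elements are beyond $S$. We call this image a \emph{copy of $D$ beyond $S$}. In a proof, a \emph{new copy} is a copy beyond all elements, separable algebras and images of charts chosen up to that point.

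\no\label{merge}
\begin{stm}{Lemma}
Let $g$ be matricial with chart $\ph:\F\to A_\infty$, and let $g'$ be matricial and beyond $\ph(\F)$. If $k=k^*\in\overline{gA_\infty g}$ commutes with $\ph(\F)$, then $(g'+k)_+$ is matricial. In particular, $g+g'$ is matricial.
\end{stm}

\begin{pf}
Let $\ph':\F'\to A_\infty$ be a chart for $g'$ with $\ph(\F)\subset\Nh(\ph')$, and let $\psi,\psi'$ be the associated maps. Since the set of matricial elements is closed, we may make two approximations. First we replace $k$ by $f(g)k$, where $f$ vanishes on some interval $[0,\delta]$. Secondly we discard the summands on which the representatives of $\ph'$ have small norm. Then $\ph'$ is injective, so $\psi'$ is multiplicative on $\Nh(\ph')$.

The map $\rho=\psi'\ph$ is internal and of order zero. Represent it by order zero maps $\rho_\nu$, using \ref{lift}, and let $q\in\F'$ be given by the projections $\chi_{[\delta,\infty)}(\rho_\nu(1))$. Put $e(t)=1/\max\{t,\delta\}$. Then $q$ commutes with $\rho(\F)$, and
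\[
q=q\,e(\rho(1))\rho(1),\qquad(1-q)f(\rho(1))=0 .
\]
For $a\in A$ we have $\rho(1)\psi'(a)=\rho\psi(a)=\psi'(a)\rho(1)$, whence
\[
q\psi'(a)=q\,e(\rho(1))\,\rho\psi(a)=\psi'(a)q .
\]
So the restriction of $\ph'$ to $(1-q)\F'(1-q)$ shows that $\ph'(1-q)$ is matricial.

By (\ref{bimod}), the element $w=\ph'(q)+k$ is orthogonal to $\ph'(1-q)$, commutes with $\ph(\F)$, and satisfies $w=w\,e(g)g$. Thus $w_+=(w_+e(g))g$ is matricial. So is the orthogonal sum $(g'+k)_+=w_++\ph'(1-q)$.
\end{pf}

\section{Matricial partitions of unity}

Here we describe the decomposition rank in terms of matricial elements, and deduce one half of the main result. We then show that much less than a partition of unity is needed.

\no\label{pou}
\begin{stm}{Proposition}
$\dr A\le n$ iff $1$ is a sum of $n+1$ matricial elements.
\end{stm}

\begin{pf}
We begin with an observation. Let $B\subset A_\infty$ be a unital subalgebra, and let $\theta_j:B\to A_\infty$ be c.p.\ maps whose sum is the inclusion. Then
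\begin{equation}\label{rn}
\theta_j(b)=\theta_j(1)b=b\theta_j(1)\qquad(b\in B),
\end{equation}
because the diagonal of $B^{n+1}$ lies in the multiplicative domain of $(b_j)\mapsto\sum\theta_j(b_j)$.

If $\dr A\le n$, the approximations can be chosen with unital maps $\psi_j$ (\cite{KW}, 4.2 and 4.3(ii)). They give charts $\ph_j$ with $\sum\ph_j\psi_j(a)=a$ for $a\in A$. By (\ref{rn}), the $\ph_j(1)$ are matricial.

Conversely, let $\ph_j$ be charts for matricial elements with sum $1$, and let $\psi_j$ be the associated maps. Then $\sum\ph_j\psi_j(a)=a$, and $\sum\ph_j$ is unital. Late coordinates, slightly rescaled, show that $\dr A\le n$.
\end{pf}

\no\label{nec}
\begin{stm}{Corollary}
If $\dr A=n<\infty$, then $A$ is $W^*$-quasidiagonal.
\end{stm}

\begin{pf}
Extend a given state $\omega$ to $A_\infty$ by taking limits along a free ultrafilter. Let $s$ be the supremum of $\omega(g)$ over all matricial contractions $g$. Given such a $g$, take a new copy $g_0',\dots,g_n'$ of a matricial partition of unity. By \ref{merge}, each $g'_j+g(1-g'_j)=g+(1-g)g'_j$ is a matricial contraction. For some $j$ we have $\omega((1-g)g_j')\ge(1-\omega(g))/(n+1)$. Hence $s\ge s+(1-s)/(n+1)$, so $s=1$. This gives \ref{convex}(iii).
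\end{pf}

\no\label{comm}
\begin{stm}{Lemma}
Suppose there are $n+1$ matricial elements whose sum is invertible, respectively full in $A_\infty\cap A'$. Then there are $n+1$ commuting ones with the same property.
\end{stm}

\begin{pf}
We may assume the given $g_j$ to be contractions. Since the unitaries span $A_\infty\cap A'$, fullness means that
\[
\textstyle\sum_{l=1}^Lu_l\big(\sum_jg_j\big)u_l^*\ge c
\]
for some $c>0$ and unitaries $u_l\in A_\infty\cap A'$. Invertibility is the case $L=1$.

Take $M$ successive new copies $g_j^{(m)},u_l^{(m)}$. Put $\bar g_j=\frac1M\sum_mg_j^{(m)}$ and $\bar u_l=\prod_mu_l^{(m)}$. These satisfy the same inequality. The $\bar g_j$ are matricial by \ref{merge}, and $\|[\bar g_i,\bar g_j]\|\le2/M$. Now apply the diagonal argument.
\end{pf}

\no\label{inv}
\begin{stm}{Lemma}
If some sum of $n+1$ matricial elements is invertible, then $\dr A\le n$.
\end{stm}

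\begin{pf}
By \ref{comm} we may assume that the given $g_j$ commute. Choose $c>0$ with $\sum g_j\ge2(n+1)c$, and put
\[
\textstyle h_j=(g_j-c)_+\big(\sum_i(g_i-c)_+\big)^{-1},\qquad f_j=\min\{g_j/c,1\}.
\]
Then $\sum h_j=1$ and $h_j\lhd f_j$.

Fix $M$. For $m=0,\dots,M$ we construct positive $H_j\in A_\infty\cap A'$ and matricial $G_j$ with $\sum H_j=m/M$ and $\|H_j-G_j\|\le1/M$. For $m=0$ take zero. Given these elements for $m$, pass to a new copy $H_j',G_j'$ and put
\[
H_j=h_j/M+H_j',\qquad G_j=f_jH_j'+(1-f_j)G_j' .
\]
Then $G_j$ is matricial by \ref{merge}, applied with $k=f_j(H_j'-G_j')$. Moreover
\[
H_j-G_j=h_j/M+(1-f_j)(H_j'-G_j')
\]
is an orthogonal sum of two terms of norm at most $1/M$. For $m=M$ we obtain $\|\sum G_j-1\|\le(n+1)/M$. The diagonal argument and \ref{pou} finish the proof.
\end{pf}

\no\label{rot}
The next criterion says that an uncovered part does no harm if it can be moved to places which are covered twice.

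\smallskip\noindent
\begin{stm}{Proposition}
Let $P_0,\dots,P_n$ be matricial. Let $(x_\rho)$ be a finite family in $A_\infty\cap A'$, and for each $\rho$ let $i(\rho)\ne j(\rho)$ be two colours. Suppose that
\begin{itemize}
\item[(1)] $P_{i(\rho)}x_\rho=x_\rho=P_{j(\rho)}x_\rho$;
\item[(2)] $x_\rho x_{\rho'}=0$ for all $\rho,\rho'$, and $x_\rho^*x_{\rho'}=0$ for $\rho\ne\rho'$;
\item[(3)] $\sum P_j+\sum x_\rho^*x_\rho$ is invertible.
\end{itemize}
Then $\dr A\le n$.
\end{stm}

\begin{pf}
Put $y_i=\sum_{i(\rho)=i}x_\rho$. After rescaling, $\|y_i\|\le1$. Let $u_i=\exp(y_i-y_i^*)$. The elements $u_i^*P_iu_i$ are matricial, so by \ref{inv} it suffices to show that their sum is invertible. If it is not, some representation has a unit vector $\xi$ with $P_iu_i\xi=0$ for all $i$.

Let $j=j(\rho)$. By (2) we have $x_\rho^*u_j=x_\rho^*$, so $x_\rho^*\xi=x_\rho^*P_ju_j\xi=0$. Hence $y_i^*\xi=0$ for all $i$. Since $y_i^2=0$, the exponential series gives
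\[
y_i^*u_i=\cos(|y_i|)\,y_i^*+|y_i|\sin|y_i| .
\]
Now $y_i^*u_i\xi=y_i^*P_iu_i\xi=0$, and it follows that $y_i\xi=0$. Therefore $u_i\xi=\xi$, $P_i\xi=0$ and $x_\rho\xi=0$ for all $i$ and $\rho$. This contradicts (3).
\end{pf}

\section{Comparison}

In this section and the next, $A$ is also $W^*$-quasidiagonal, with $\dn A\le n<\infty$. We show that each colour of a nuclear dimension approximation is matricial up to a remainder of negligible rank, and that this remainder can be moved almost centrally.

\no\label{large}
Put $\delta=1/(2n+2)$. Fix a continuous $f:[0,1]\to[0,1]$ which vanishes on $[0,\delta/2]$ and equals $1$ on $[\delta,1]$. For sequences in $\prod F_\nu$, we write $\rk Z_\nu=o(\rk T_\nu)$ if there are $\eps_\nu\to0$ such that $\rk Z_\nu\le\eps_\nu\rk T_\nu$ in \emph{every} simple summand of $F_\nu$.

\smallskip\noindent
\begin{stm}{Lemma}
Let $B\subset A_\infty$ be a small $C^*$-algebra containing $A$. There are contractive charts $\ph_j:\F_j\to A_\infty$ and c.p.c.\ order zero maps $\psi_j:B\to\F_j$, $j=0,\dots,n$, with $\sum\ph_j\psi_j=\mathrm{id}_B$, such that the following holds for each $j$.

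Write $\psi_j=h\sigma$, where $h=\psi_j(1)$ and $\sigma$ is the supporting $*$-homomorphism. Let finitely many $T\in\F_j$ with $Tf(h)=T$ be given, with representatives $(T_\nu)$. Then there is a projection $p\in\overline{h\F_jh}$, commuting with $\sigma(B)$, such that each $T(1-p)$ has a representative of rank $o(\rk T_\nu)$.
\end{stm}

\begin{pf}
By \cite{WZ2}, Proposition 3.2, there are contractive charts $\ph_j$ and order zero maps $\psi_j:A\to\F_j$, induced by c.p.c.\ maps, with $\sum\ph_j\psi_j=\mathrm{id}_A$. We first work with these, for each $j$ separately.

Given $(X,\eps)$, use \ref{convex}(iv) to find a convex combination $\sum\lambda_sg_s\ge1-\eps$ of $(X,\eps)$-matricial elements. Composing the order zero map belonging to $g_s$ with $\psi_j$ gives an order zero map $\rho_s$ with $\rho_s(1)=h\sigma(g_s)$. Lift $\rho_s$ by (O1). Let $p_s$ be given by the spectral projections for $[\delta/8,\infty)$ of the lifts of $\rho_s(1)$. Then $p_s$ commutes with the image of $\rho_s$. With $e(t)=1/\max\{t,\delta/16\}$ we have
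\[
p_s=he(h)p_s,\qquad\|[p_s,\sigma(a)]\|\le16\eps/\delta\quad(a\in X).
\]
The first relation holds because $\rho_s(1)\le h$ and these two elements commute. The second holds because $\rho_s(1)\sigma(a)$ and $\sigma(a)\rho_s(1)$ are within $\eps$ of one element of the image of $\rho_s$.

Furthermore $p_s\ge u(h\sigma(g_s))$, where $u$ rises from $0$ to $1$ on $[\delta/8,\delta/4]$. Functional calculus gives $f(h)(1-p_s)f(h)\le2f(h)^2\sigma(1-g_s)$, whence
\[
\textstyle\|f(h)(1-\sum_s\lambda_sp_s)f(h)\|\le2\eps .
\]
Since $\sigma(a)p_s=\psi_j(a)e(h)p_s$, all three displayed relations are relations in $\F_j$. So they hold approximately in all late coordinates.

Let $(X_\nu)$ witness that $B$ is small. For each $\nu$, carry out this construction for $(X_\nu,1/\nu)$. Select a coordinate so late that, for all $j$, the three relations hold up to $1/\nu$, and so do the approximation property and the order zero identity on $X_\nu$. The selected coordinates define new maps $\ph_j$ and $\psi_j$ as in the statement, together with projections $p_{\nu,s}$ and weights $\lambda_{\nu,s}$. Any sequence $(p_\nu)$ which agrees in each simple summand with some $p_{\nu,s}$ defines a projection in $\overline{h\F_jh}$ commuting with $\sigma(B)$. Moreover,
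\[
\textstyle\eps_\nu:=\sum_T\|T_\nu(1-\sum_s\lambda_{\nu,s}p_{\nu,s})T_\nu^*\|\longrightarrow0 .
\]

In a given simple summand, form the sum of the ratios $\Tr(T_\nu(1-p_{\nu,s})T_\nu^*)/\rk T_\nu$ over those $T$ which do not vanish there. Its weighted average over $s$ is at most $\eps_\nu$. Choose $s$ for which it is at most $\eps_\nu$, and let $p_\nu=p_{\nu,s}$ in this summand. Then at most $\eps_\nu^{1/2}\rk T_\nu$ singular values of $T_\nu(1-p_\nu)$ exceed $\eps_\nu^{1/4}$. Discarding the other singular values gives the required representative.
\end{pf}

\no\label{si}
\begin{stm}{Proposition}
For every $(X,\eps)$ there are finitely many pairs $b_\alpha\lhd b_\alpha'$ in $A$ with the following property. Let $S$ be small, and let $v,k_0,\dots,k_n\in A_\infty\cap A'$ be positive contractions such that $b_\alpha v\in\langle b'_\alpha k_j\rangle$ in $A_\infty$ for all $\alpha$ and $j$. Then there are matricial contractions $g_0,\dots,g_n$ beyond $S$, and elements $x_j\in\overline{k_jA_\infty}$, such that $\|[x_j,a]\|<\eps$ for $a\in X$ and
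\[
\textstyle x_jx_j^*\le2g_j,\qquad x_j^*x_j\le v+\eps,\qquad v\le4\sum_j(g_j+x_j^*x_j)+\eps .
\]
\end{stm}

\begin{pf}
We may assume that $X$ consists of contractions. Put $X'=\{1,a,a^*,a^*a\mid a\in X\}$, and let $\eta>0$ be small in terms of $\eps$ and $n$.

\emph{Step 1: the pairs.} Choose a convex combination $\sum\lambda_sc_s\ge1-\eta$ of $(X',\eta^2)$-matricial elements, with supporting $*$-homomorphisms $\pi_s:E_s\to A^{**}$. Let $\alpha$ run through the simple summands of all the $E_s$, with matrix units $e^\alpha_{kl}$. For $a\in X'$, let the scalar matrix $a_\alpha$ be the $\alpha$-component of the contraction $y$ from \ref{local}. For $i=1,2$, let $f_i$ rise linearly from $0$ to $1$ on $[i\eta,(i+1)\eta]$. Put
\[
b_\alpha=(c_s-3\eta)_+\pi_s(e^\alpha_{11}),\quad b'_\alpha=f_2(c_s)\pi_s(e^\alpha_{11}),\quad b''_\alpha=f_1(c_s)^2\pi_s(e^\alpha_{11}),
\]
so that $b_\alpha\lhd b'_\alpha\lhd b''_\alpha$. Let $U_\alpha$ be the row with entries $f_1(c_s)\pi_s(e^\alpha_{k1})$, and $C_\alpha$ the column with entries $\lambda_s^{1/2}(c_s-3\eta)_+^{1/2}\pi_s(e^\alpha_{1k})$. We have $\|\chi_{[\eta,1]}(c_s)(a-\pi_s(y))\|\le\eta$. Hence, for $a\in X'$,
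\begin{equation}\label{coarse}
\textstyle\|U_\alpha^*aU_\alpha-a_\alpha\otimes b''_\alpha\|\le\eta,\quad\|\sum C_\alpha^*a_\alpha C_\alpha-a\|\le5\eta,\quad\sum C_\alpha^*C_\alpha\le1 .
\end{equation}

\emph{Step 2: the elements $g_j$.} Let $S,v,k_j$ be given. Choose a small $C^*$-algebra $B$ containing these and $A$, so large that the ideal memberships hold in $B$. Apply \ref{large}. Fix $j$ and drop it from the notation. Multiplying (\ref{rn}) by $\ph(x)$ and cancelling $\ph(1)$, we get
\begin{equation}\label{tame}
\ph(y)b=\ph(y\sigma(b)),\qquad b\ph(y)=\ph(\sigma(b)y)\qquad(y\in\overline{h\F h},\ b\in B).
\end{equation}
The same identities hold for $\ph^{1/2}$.

Put $d=(h-\delta)_+^{1/2}$ and $m_\alpha=d^2\sigma(b'_\alpha k)$. The entries of $C_\alpha v^{1/2}$ lie in $\langle b_\alpha v\rangle\subset\langle b_\alpha'k\rangle$. So those of $d\sigma(C_\alpha v^{1/2})$ lie in the ideal $\langle m_\alpha\rangle$ of $\F$. Let $Q_{\alpha,\nu}$ be the spectral projections for $[\gamma,\infty)$ of a positive representative of $m_\alpha$; then $Q_\alpha\in\overline{m_\alpha\F m_\alpha}$. If $\gamma>0$ is small enough, we can approximate $d\sigma(C_\alpha v^{1/2})$ by a column $T_\alpha$ whose entries are finite sums of elements of $\F Q_\alpha\F d$. By (\ref{coarse}), we can do this so well that
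\begin{equation}\label{T}
\textstyle\|\sum T_\alpha^*a_\alpha T_\alpha-d^2\sigma(va)\|\le6\eta\quad(a\in X'),\qquad\sum T_\alpha^*T_\alpha\le2 .
\end{equation}
The entries of $T_\alpha$ have representatives whose rank, in each summand, is at most a constant multiple of $\rk Q_{\alpha,\nu}$.

Let $p$ be the projection which \ref{large} provides for the $Q_\alpha$ and the entries of the $T_\alpha$. By (\ref{tame}), the restriction of $\ph$ to $p\F p$ shows that $g:=\ph(p)$ is matricial and beyond $S$.

\emph{Step 3: moving the remainder.} The element $Q_\alpha(1-p)$ has a representative $(Z_{\alpha,\nu})$ of rank $o(\rk Q_{\alpha,\nu})$. There are also projections $R_{\alpha,\nu}$ of rank $o(\rk Q_{\alpha,\nu})$ such that $R_\alpha$ is a left unit for the entries of $T_\alpha(1-p)$. We claim that there are $w_\alpha=Q_\alpha w_\alpha\in\F$ with
\[
w_\alpha^*w_\alpha=R_\alpha,\qquad pw_\alpha=w_\alpha,\qquad w_\alpha^*\sigma(U_\alpha^*aU_\beta)w_\beta=0\quad(\alpha\ne\beta,\ a\in X').
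\]

To see this, choose representatives for the finitely many entries $L$ of the matrices $Q_\alpha\sigma(U_\alpha^*aU_\beta)Q_\beta$. In a given simple summand of $F_\nu$, treat the indices $\alpha$ in order of increasing $\rk Q_{\alpha,\nu}$. We need a subspace of dimension $\rk R_{\alpha,\nu}$ in the range of $Q_{\alpha,\nu}$. It has to be orthogonal to the ranges of $Z_{\alpha,\nu}$ and of all $L_\nu w_{\beta,\nu}$ and $L_\nu^*w_{\beta,\nu}$ with $\beta$ earlier than $\alpha$. By the choice of order, these ranges have total dimension $o(\rk Q_{\alpha,\nu})$. So for large $\nu$ the subspace exists in every summand, and we let $w_{\alpha,\nu}$ map the range of $R_{\alpha,\nu}$ isometrically onto it. This proves the claim.

Now put
\[
\textstyle y=\sum_\alpha\sigma(U_\alpha)\,w_\alpha T_\alpha(1-p),\qquad e=(1-p)d^2(1-p)\sigma(v).
\]
Then $y=py\in\overline{h\F h}$, and $e$ commutes with $\sigma(A)$. Since $\sigma(b''_\alpha)Q_\alpha=Q_\alpha$, the estimates (\ref{coarse}) and (\ref{T}) give
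\[
\|y^*\sigma(a)y-e\sigma(a)\|\le8\eta\qquad(a\in X').
\]
In particular $\|y^*y-e\|\le8\eta$ and $\|y\|^2\le2$. Expanding the square gives $\|\sigma(a)y-y\sigma(a)\|^2\le32\eta$ for $a\in X$. Also $\sigma(k^{1/l})y\to y$ as $l\to\infty$, because this holds for each $Q_\alpha$ in place of $y$.

Set $x=\ph^{1/2}(y)$. By (\ref{tame}), $x$ lies in $\overline{kA_\infty}$ and satisfies the commutator estimate. Moreover $xx^*=\ph(yy^*)\le2g$ and $x^*x\le\ph(e)+8\eta\le v+8\eta$.

Finally, $d^2\sigma(v)\le2p+2e$, so $\ph(d^2)v\le2g+2x^*x+16\eta$. Sum over $j$. The elements $\ph_j(d_j^2)$ commute with $v$, and their sum is at least $1-(n+1)\delta=\frac12$. This gives the last inequality.
\end{pf}

\no\label{face}
\begin{stm}{Corollary}
For every $\kappa>0$ there are a separable unital $C^*$-algebra $D\subset A_\infty\cap A'$ and commuting matricial elements $g_0,\dots,g_n\in D$ such that $w:=1-\sum g_j$ is positive and $(\kappa-w)_+$ is full in $D$.
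\end{stm}

\begin{pf}
Apply \ref{si} with $v=k_j=1$, followed by the diagonal argument. We obtain matricial $g_j$ and $x_j\in A_\infty\cap A'$ with $x_jx_j^*\le2g_j$ and $1\le4\sum(g_j+x_j^*x_j)$. So $\sum g_j$ is full in $A_\infty\cap A'$. By \ref{comm} we may assume that the $g_j$ commute. After rescaling, the assertion holds for some $\kappa<1$.

It remains to pass from $\kappa$ to $\kappa^2$. Take a new copy $D',g_j',w'$. The elements $g_jw'+g_j'$ commute, are matricial by \ref{merge}, and add up to $1-ww'$. The product $(\kappa-w)_+(\kappa-w')_+$ is full in $C^*(D,D')$ and lies in $\langle(\kappa^2-ww')_+\rangle$.
\end{pf}

\section{Overlaps}

To apply \ref{rot} and \ref{si} we need places which are covered twice. We shall use a family of colourings of a simplex depending on a parameter $\theta$, in which a given point is covered twice unless $\theta$ is close to one particular value $t$. The following lemma chooses $\theta$ as a central sequence which cannot be close to $t$ wherever something remains uncovered.

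\no\label{param}
\begin{stm}{Lemma}
For each $N\in\N$ there is $\gamma\in(0,1)$ with the following property. Let $S\supset A$ be small. Let $t_0,\dots,t_n\in S$ be self-adjoint, and let $\beta_r\lhd\beta_r'$, $r=1,\dots,N$, be elements of $S$ commuting with the $t_j$. Then there are $\theta_0,\dots,\theta_n,v\in A_\infty\cap S'$ with $1\le\theta_j\le2$ and $0\le v\le1$, and matricial contractions $p_j$ beyond $S\cup\{\theta_j\}$, such that $v+\sum p_j\ge1$ and
\[
\beta_rv\in\big\langle\beta_r'\,(|\theta_j-t_j|-\gamma)_+\big\rangle\qquad\text{for all }r,j .
\]
\end{stm}

\begin{pf}
Put
\[
L=4N,\qquad\eta=\frac1{4L},\qquad\gamma=\frac\eta{64L},\qquad\tau=\frac1{16(n+1)} .
\]
Choose $M\ge4L$ with $2L/(M\tau)<\eta/(32L)$. For $i=0,1,2$, let $f_i$ rise linearly from $0$ to $1$ on $[i\tau,(i+1)\tau]$.

\emph{Step 1: construction.} Take $M$ successive new copies $D^{(m)},g_j^{(m)},w^{(m)}$ of the data of \ref{face} for $\kappa=\frac14$. The commuting elements $\bar g_j=\frac1M\sum_mg_j^{(m)}$ are matricial. Passing to a copy of the algebra generated by all $D^{(m)}$, we may assume that it commutes with $S$ and that the $\bar g_j$ are beyond $S$. Put
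\[
\textstyle p_j=f_2(\bar g_j),\qquad v=\prod_j(1-p_j),\qquad\zeta=\dist\big(\frac1{4L}\sum_mw^{(m)},\Z\big).
\]
Then $v+\sum p_j\ge1$ and $0\le\zeta\le\frac12$.

Fix $j$, and write $\bar g=\bar g_j$ and $t=t_j$. Let $\ph:\F\to A_\infty$ be a chart for $\bar g$ with $S\subset\Nh(\ph)$, and let $\psi$ be the associated map. For $l=0,\dots,L-1$ choose continuous functions $e_l:\R\to[0,1]$ with disjoint supports, such that $e_l=1$ within distance $\eta$ of $1+l/L$. Choose positive representatives $(E_{l,\nu})$ of $E_l:=\psi(e_l(t))$ with $\sum_lE_{l,\nu}\le1$. Let $P_{r,\nu}$ be the spectral projections for $[\frac12,\infty)$ of a positive representative of $\psi(\beta_r')$.

Consider one simple summand of $F_\nu$. For each $r$, the inequality
\begin{equation}\label{label}
\Tr(P_{r,\nu}E_{l,\nu})\le\tfrac14\Tr(P_{r,\nu})
\end{equation}
fails there for at most three values of $l$. Since $L>3N$, we can label the summand by an $l$ for which (\ref{label}) holds for all $r$. Let $z_l\in\F$ be the central projection formed by the summands with label $l$. Put
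\[
\textstyle\theta^0=1+\sum_l\frac lL\,f_0(\ph)(z_l),\qquad\theta=\theta_j=\theta^0+\eta\,(1-f_1(\bar g))\,\zeta .
\]
Then $1\le\theta\le2$, and by (\ref{bimod}) both elements commute with $S$. Since $f_2(1-f_1)=0$ and $f_2f_0=f_2$, we have
\[
\textstyle\theta p_j=p_j\theta=f_2(\ph)\big(\sum_l(1+\frac lL)z_l\big).
\]
So the chart $f_2(\ph)$ shows that $p_j$ is beyond $S\cup\{\theta\}$.

Now fix $r$ and drop it from the notation. Let $J=\langle\beta'(|\theta-t|-\gamma)_+\rangle$, and represent $A_\infty$ on a Hilbert space $\mathcal H$ with kernel $J$. On $\overline{\beta'\mathcal H}$ we have $\|\theta-t\|\le\gamma$, and therefore $\|\theta^0-t\|\le\eta$.

\emph{Step 2: $\beta(\bar g-\tau)_+\in J$.} Let $\tilde\ph$ be obtained from $\ph$ by applying the function $(\,\cdot\,-\tau)_+$. Then $I=\tilde\ph^{-1}(J)$ is an ideal of $\F$ containing $\ker\ph$. The element $\theta^0$ acts as $1+l/L$ on $\tilde\ph(z_l)$, so $\tilde\ph(z_l)\beta'(1-e_l(t))\in J$. With $E=\sum z_lE_l$, this says that $\psi(\beta')(1-E)\in I$. Since $P\in\F\psi(\beta')$, we get $P(1-E)P\in I$.

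By (\ref{label}), in each summand $P_\nu(1-E_\nu)P_\nu$ has at least $\frac12\rk P_\nu$ eigenvalues $\ge\frac12$. Hence $P\in I$. Also $\psi(\beta)(1-\psi(\beta'))\in I$ and $1-P\in(1-\psi(\beta'))\F$, so $\psi(\beta)(1-P)\in I$. Thus $\psi(\beta)\in I$, which is the assertion.

\emph{Step 3: $\beta v\in J$.} Restrict to $\mathcal H_0=\overline{\beta\mathcal H}$, which is invariant under $t$, $\theta^0$ and all $D^{(m)}$. There $\bar g\le\tau$ by Step 2, so
\[
\|\theta^0+\eta\zeta-t\|\le\gamma .
\]
Let $C$ be the commutative unital $C^*$-algebra on $\mathcal H_0$ generated by $t$ and all $g_i^{(m)}$. Let $\chi$ be a character of $C$, and extend it to a state of $\mathcal B(\mathcal H_0)$. Its GNS vector is a joint eigenvector for $C$. The operator $\theta^0$ commutes with $\bar g$ and satisfies $\prod_l(\theta^0-1-\frac lLf_0(\bar g))=0$. Hence there is $l=l(\chi)$ with
\begin{equation}\label{char}
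\big|1+\tfrac lLf_0(\chi(\bar g))+\eta\chi(\zeta)-\chi(t)\big|\le\gamma .
\end{equation}

Characters can be changed in one copy at a time. Indeed, let $C_m\subset C$ be generated by $1$, $t$ and the $g_i^{(m')}$ with $m'\ne m$. This algebra commutes with $D^{(m)}$, in which $(\frac14-w^{(m)})_+$ is full. So $c\,(\frac14-w^{(m)})_+\ne0$ for all nonzero $c\in C_m$. By compactness, every character of $C_m$ extends to a character $\chi$ of $C$ with $\chi(w^{(m)})\le\frac14$.

Suppose that $v\ne0$ on $\mathcal H_0$, and take $\chi_0$ with $\chi_0(v)>0$. Then $\chi_0(\bar g_i)<3\tau$ for all $i$, so the mean of the $\chi_0(w^{(m)})$ exceeds $\frac34$. Thus $\chi_0(w^{(m)})\ge\frac12$ for at least $M/2\ge2L$ values of $m$. Changing $2L$ of these copies one after the other, we obtain characters $\chi_0,\dots,\chi_{2L}$. They agree on $t$, and their values on $\bar g$ differ by at most $2L/M$. At each step, the value on $\sum_mw^{(m)}$ decreases by an amount in $[\frac14,1]$.

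The values on $\frac1{4L}\sum_mw^{(m)}$ therefore lie in the union of two intervals of the form $[k/2,(k+1)/2]$, $k\in\Z$. One of these intervals contains $L+1$ of them, and the corresponding values on $\zeta$ are $1/(16L)$-separated. Two of these $L+1$ characters have the same $l(\chi)$. Now (\ref{char}) gives
\[
\frac\eta{16L}\le2\gamma+\frac{2L}{M\tau}<\frac\eta{16L},
\]
a contradiction.
\end{pf}

\no\label{overlap}
\begin{stm}{Proposition}
Suppose $n\ge1$, and let $b_\alpha\lhd b'_\alpha$ be finitely many pairs in $A$. Then there are matricial contractions $P_0,\dots,P_n$ and positive contractions $v,K_{ij}\in A_\infty\cap A'$, $i\ne j$, such that
\[
\textstyle v+\sum_jP_j\ge1,\qquad K_{ij}\lhd P_i,\quad K_{ij}\lhd P_j,\qquad b_\alpha v\in\sum_{i\ne j}\langle b'_\alpha K_{ij}\rangle\quad\text{for all }\alpha .
\]
\end{stm}

\begin{pf}
Let $N$ be the number of triples $(\alpha,i,j)$ with $i\ne j$, and take $\gamma$ from \ref{param}. Put
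\[
\mu=\frac\gamma{12(n+1)},\qquad\mu_j=\mu^{j+1},\qquad\kappa=\frac{\gamma\mu_n}8 .
\]
In the simplex $\Delta=\{s\in[0,1]^{n+1}\mid\sum s_i\le1\}$ consider, for $i\ne j$, the open sets
\[
U_{ij}=\{s_i>3\mu\}\cap\big(\{s_j>3\mu_j\}\cup\{s_i+s_j>1-\gamma\mu_j/2\}\big).
\]
They cover $\Delta_0=\{s\in\Delta\mid\sum s_i\ge1-\kappa\}$. Indeed, a largest coordinate $s_i$ of a point of $\Delta_0$ exceeds $3\mu$. If $s_j\le3\mu_j$ for all $j\ne i$, then the least $j\ne i$ satisfies
\[
s_i+s_j\ge1-\kappa-3n\mu\mu_j>1-\gamma\mu_j/2 .
\]
Choose continuous functions $h_{ij}\lhd h'_{ij}$ supported in $U_{ij}$, with $\sum h_{ij}>0$ on $\Delta_0$.

Take $D$ and $g=(g_0,\dots,g_n)$ from \ref{face} for this $\kappa$. Then $\sum h_{ij}(g)$ is full in $D$. Let $S$ be the $C^*$-algebra generated by $A$, $D$ and the images of charts for the $g_i$. Apply \ref{param} to $S$, the elements $t_j=g_j/\mu_j$ and the pairs $b_\alpha h_{ij}(g)\lhd b'_\alpha h'_{ij}(g)$. We obtain $\theta_j$, $p_j$ and $v$.

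Let $K_{ij}$ be a contractive positive multiple of $h'_{ij}(g)(|\theta_j-t_j|-\gamma)_+$. Then $b_\alpha h_{ij}(g)v\in\langle b'_\alpha K_{ij}\rangle$. Since $b_\alpha v$ commutes with $D$, fullness gives $b_\alpha v\in\sum\langle b'_\alpha K_{ij}\rangle$.

Let $u:\R\to[0,1]$ rise linearly from $0$ to $1$ on $[0,\gamma/2]$, and put
\[
Y_j=u(t_j-\theta_j)+\sum_{i\ne j}u\Big(\theta_j-\frac{1-g_i}{\mu_j}\Big).
\]
The summands are supported where $g_j>\mu_j\theta_j$, respectively where $g_i>1-\mu_j\theta_j$. As $\sum g_i\le1$, they are pairwise orthogonal. Each has the form $zg_i$, where $z\ge0$ is a continuous function of $g_i$ and $\theta_j$, and such a $z$ commutes with the image of the chart for $g_i$. So $Y_j$ is matricial, with a chart whose image lies in $C^*(S,\theta_j)$. Since $p_j$ is beyond this algebra, \ref{merge} shows that
\[
P_j=\min\{Y_j+p_j,1\}
\]
is matricial. It dominates both $Y_j$ and $p_j$. In particular $v+\sum P_j\ge1$.

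It remains to see that $Y_i$ and $Y_j$ act as units on $K_{ij}$. On $U_{ij}$ we have $t_i>3$, so the first summand of $Y_i$ acts as a unit on $h'_{ij}(g)$. For $Y_j$, consider a point of the joint spectrum of $(g,\theta_j)$ at which $K_{ij}\ne0$. If $t_j-\theta_j>\gamma$, the first summand of $Y_j$ equals $1$. If $\theta_j-t_j>\gamma$, then $t_j<3$, so $g_i+g_j>1-\gamma\mu_j/2$. Hence $\theta_j-(1-g_i)/\mu_j>\gamma/2$, and the $i$-th summand of $Y_j$ equals $1$.
\end{pf}

\section{Decomposition rank and nuclear dimension}

We can now put the pieces together.

\no\label{main}
\begin{stm}{Theorem}
Let $A$ be a separable $C^*$-algebra. If $A$ is $W^*$-quasidiagonal, then $\dr A=\dn A$. Otherwise $\dr A=\infty$.
\end{stm}

\begin{pf}
By \ref{conv} and \ref{rem}(iii) we may assume $A$ to be unital. The second statement is \ref{nec}. So let $A$ be $W^*$-quasidiagonal with $n=\dn A<\infty$. If $n=0$, then $A$ is $AF$. For $n\ge1$ we verify the hypotheses of \ref{rot}.

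Given $(X,\eps)$, take the pairs $b_\alpha\lhd b'_\alpha$ from \ref{si}. Then take $P_j$, $v$ and $K_{ij}$ from \ref{overlap}, together with a separable subalgebra of $A_\infty$ in which the ideal memberships hold.

We first make the overlaps orthogonal. Let $\rho$ run through the $R=n(n+1)^2$ triples $(i,j,l)$ of colours with $i\ne j$. Take successive new copies $D^{(\rho)},g_j^{(\rho)},w^{(\rho)}$ of the data of \ref{face} for $\kappa=\frac14$. Put
\[
e_\rho=(2w^{(\rho)}-1)_+,\qquad c_\rho=(\tfrac14-w^{(\rho)})_+\prod_{\rho'\ne\rho}e_{\rho'},
\]
\[
v'=v\prod_\rho e_\rho,\qquad k_l=\sum_{i\ne j}K_{ij}\,c_{(i,j,l)} .
\]
The $c_\rho$ are orthogonal to each other and to $v'$. By fullness, $\prod_{\rho'}e_{\rho'}$ lies in each of the ideals $\langle c_\rho\rangle$ of the algebra generated by the new copies. This algebra commutes with everything chosen before, so $b_\alpha v'\in\langle b'_\alpha k_l\rangle$ for all $\alpha$ and $l$.

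By \ref{merge}, the elements $P_j'=P_j+2\sum_\rho g_j^{(\rho)}$ are matricial. Since $1-e_\rho\le2\sum_jg_j^{(\rho)}$, we have $v'+\sum P_j'\ge1$.

Now apply \ref{si} to $v'$ and the $k_l$, with $S$ containing the $P_j$ and the images of charts for the $P_j'$. We obtain matricial contractions $g_l$ and elements $x_l\in\overline{k_lA_\infty}$. By \ref{merge},
\[
P_j''=\min\{P_j'+g_j,1\}
\]
is matricial. It dominates both $P_j$ and $(P_j'+g_j)/(2R+2)$.

Let $f:[0,1]\to[0,1]$ be continuous, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,1]$. For $\rho=(i,j,l)$ put $x_\rho=f(w^{(\rho)})x_l$. Then $x_\rho\in\overline{K_{ij}c_\rho A_\infty}$ and $x_l=\sum_{i\ne j}x_{(i,j,l)}$. Consequently
\[
P_i''x_\rho=x_\rho=P_j''x_\rho,\qquad x_\rho^*x_{\rho'}=0\quad(\rho\ne\rho'),\qquad\|[x_\rho,a]\|<\eps\quad(a\in X).
\]
We have $\|x_\rho\|^2\le2$, $x_\rho^*x_\rho\le v'+\eps$ and $v'x_{\rho'}=0$. So $\|x_\rho x_{\rho'}\|^2\le2\eps$ for all $\rho,\rho'$. Finally,
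\[
1-\eps\le\sum_jP_j'+4\sum_l(g_l+x_l^*x_l)\le(8R+8)\Big(\sum_jP_j''+\sum_\rho x_\rho^*x_\rho\Big).
\]
The number of elements and the constant $8R+8$ depend only on $n$. The diagonal argument therefore gives elements satisfying the hypotheses of \ref{rot}, and $\dr A\le n$.
\end{pf}

\no
\begin{stm}{Corollary}
If $A$ is separable and $\dr A<\infty$, then $\dr A=\dn A$.
\end{stm}

\no\label{typeI}
\begin{stm}{Corollary}
Let $A$ be separable and of type I, and let $n\in\N$. Then $\dr A\le n$ if and only if $A$ is strongly quasidiagonal and $\dn A\le n$.
\end{stm}

\begin{pf}
Every factor representation of $A$ is quasi-equivalent to an irreducible one. So by \ref{rem} and \ref{convex}, $A$ is $W^*$-quasidiagonal iff it is strongly quasidiagonal.
\end{pf}

\section{Examples and concluding remarks}

\no
$W^*$-quasidiagonality involves no dimension bound, and it is often easy to check.

\smallskip\noindent
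\textsc{Examples:} (i) Irreducible representations of liminal algebras are quasidiagonal. So separable liminal algebras, and in particular subhomogeneous ones, are $W^*$-quasidiagonal, as in \ref{typeI}.

(ii) By \ref{convex}(iv), applied to unitizations, a separable algebra is $W^*$-quasidiagonal if it is locally approximated by $W^*$-quasidiagonal subalgebras. Hence $\dr A=\dn A$ for every separable approximately subhomogeneous $A$, whatever its dimension growth and ideal structure. The same holds for separable algebras of locally finite decomposition rank.

(iii) Tensoring matricial elements in \ref{convex}(iv), and using \ref{rem}(iii), we see that $W^*$-quasidiagonality of separable algebras passes to minimal tensor products. So $\dr(A\otimes\Zh)=\dn(A\otimes\Zh)$ if $A$ is separable and $W^*$-quasidiagonal. The preprint \cite{OA} bounds the right hand side by $1$ for nuclear $A$. Granting that result, which is used nowhere else in this paper, the bound $2$ of \cite{ENST} improves to $1$.

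\no
Finally we show that \ref{nec} is strictly stronger than \cite{KW}, Theorem 4.4, and that strong quasidiagonality cannot replace $W^*$-quasidiagonality in \ref{main}. The obstruction is a trace which does not vanish on an index. Liu and Zhang \cite{LZ} use the same obstruction, for a very similar extension, to rule out local subhomogeneity.

\smallskip\noindent
\begin{stm}{Proposition}
There is a separable unital strongly quasidiagonal $C^*$-algebra $A$ with $\dn A\le2$, all of whose tracial states factor through a commutative quotient, which is not $W^*$-quasidiagonal. In particular, $\dr A=\infty$.
\end{stm}

\begin{pf}
Let $B$ be a simple unital $AF$ algebra with extremal tracial states $\tau_1,\tau_2$ and a projection $e$ such that $\tau_1(e)<\frac12<\tau_2(e)$. Let $V$ be the unilateral shift, and put
\[
s=e\otimes V+(1-e)\otimes V^*,\qquad A=C^*(B\otimes\Kh,s).
\]
Then $A$ is an essential extension of $C(S^1)$ by $B\otimes\Kh$. The estimate $\dn A\le\dn J+\dn A/J+1$ of \cite{WZ2}, Proposition 2.9, gives $\dn A\le2$. Tracial states vanish on the stable ideal.

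The range of the index map is generated by $[1-e]-[e]$, so it contains no nonzero positive class. By Spielberg's theorem \cite{Sp}, an extension of a separable commutative algebra by an $AF$ algebra with this property is $AF$ embeddable, and hence quasidiagonal. An irreducible representation of $A$ is either a character, or is faithful and has no nonzero compact operator in its image. In the second case it is quasidiagonal by Voiculescu's theorem. It suffices to test irreducible representations (\cite{BK}, Proposition 2.8), so $A$ is strongly quasidiagonal.

Now represent $A$ so that it generates the $\mathrm{II}_\infty$ factor $\pi_{\tau_1}(B)''\,\bar\otimes\,\mathcal B(\ell^2)$, with trace $\Tr$. There $s$ is Breuer--Fredholm, of index $1-2\tau_1(e)\ne0$. Suppose that $F$, $p$ and $y$ are as in \ref{def} for $X=\{s\}$. Then $s'=y+(1-p)s(1-p)$ is within $2\eps$ of $s$. The index is locally constant \cite{Br}, so $s'$ has the same index as $s$ if $\eps$ is small.

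The kernel projections of $y$ and $y^*$ in $F$ are equivalent, so $y$ does not contribute to this index. The kernel projection $q\le1-p$ of $(1-p)s(1-p)$ satisfies $\|sq\|<\eps$. Hence
\[
\Tr(q)\le2\Tr\big((1-s^*s)(1-p)\big),
\]
and a similar estimate holds for the cokernel. These bounds tend to zero as $p\to1$ strongly, because $1-s^*s$ and $1-ss^*$ have finite trace. So the index of $s$ is zero, a contradiction.
\end{pf}

\begin{thebibliography}{BBSTWW}

\bibitem[BK]{BK} B. Blackadar and E. Kirchberg, \emph{Inner quasidiagonality and strong NF algebras}, Pacific J. Math. 198 (2001).

\bibitem[BBSTWW]{BBSTWW} J. Bosa, N. P. Brown, Y. Sato, A. Tikuisis, S. White and W. Winter, \emph{Covering dimension of $C^*$-algebras and 2-coloured classification}, Mem. Amer. Math. Soc. 257 (2019).

\bibitem[BW]{BW} L. Brake and W. Winter, \emph{The Toeplitz algebra has nuclear dimension one}, Bull. London Math. Soc. 51 (2019).

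\bibitem[Br]{Br} M. Breuer, \emph{Fredholm theories in von Neumann algebras I, II}, Math. Ann. 178 (1968) and 180 (1969).

\bibitem[BCW]{BCW} N. P. Brown, J. R. Carri\'on and S. White, \emph{Decomposable approximations revisited}, arXiv:1602.00021.

\bibitem[CE]{CE} J. Castillejos and S. Evington, \emph{Nuclear dimension of simple stably projectionless $C^*$-algebras}, Anal. PDE 13 (2020).

\bibitem[CETWW]{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White and W. Winter, \emph{Nuclear dimension of simple $C^*$-algebras}, Invent. Math. 224 (2021).

\bibitem[ENST]{ENST} G. A. Elliott, Z. Niu, L. Santiago and A. Tikuisis, \emph{Decomposition rank of approximately subhomogeneous $C^*$-algebras}, Forum Math. 32 (2020).

\bibitem[HKW]{HKW} I. Hirshberg, E. Kirchberg and S. White, \emph{Decomposable approximations of nuclear $C^*$-algebras}, Adv. Math. 230 (2012).

\bibitem[KR]{KR} E. Kirchberg and M. R{\o}rdam, \emph{Central sequence $C^*$-algebras and tensorial absorption of the Jiang--Su algebra}, J. Reine Angew. Math. 695 (2014).

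\bibitem[KW]{KW} E. Kirchberg and W. Winter, \emph{Covering dimension and quasidiagonality}, Internat. J. Math. 15 (2004). We follow the numbering of arXiv:math/0207164.

\bibitem[Li]{Li} H. Lin, \emph{$C^*$-algebras of essentially tracially rank one}, arXiv:2610.14711.

\bibitem[LZ]{LZ} Z. Liu and T. Zhang, \emph{Approximate subhomogeneity in extensions of $C^*$-algebras of real rank zero}, arXiv:2611.41783.

\bibitem[MS]{MS} H. Matui and Y. Sato, \emph{Strict comparison and $\Zh$-absorption of nuclear $C^*$-algebras}, Acta Math. 209 (2012).

\bibitem[OA]{OA} OpenAI, \emph{Nuclear dimension and Jiang--Su stability without elementary subquotients}, preprint, September 2026, github.com/openai/math.

\bibitem[Po]{Po} S. Popa, \emph{On local finite dimensional approximation of $C^*$-algebras}, Pacific J. Math. 181 (1997).

\bibitem[RT]{RT} L. Robert and A. Tikuisis, \emph{Nuclear dimension and $\Zh$-stability of non-simple $C^*$-algebras}, Trans. Amer. Math. Soc. 369 (2017).

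\bibitem[Sp]{Sp} J. Spielberg, \emph{Embedding $C^*$-algebra extensions into AF algebras}, J. Funct. Anal. 81 (1988).

\bibitem[Wi]{Wi} W. Winter, \emph{Decomposition rank of subhomogeneous $C^*$-algebras}, Proc. London Math. Soc. 89 (2004).

\bibitem[WZ1]{WZ1} W. Winter and J. Zacharias, \emph{Completely positive maps of order zero}, M\"unster J. Math. 2 (2009).

\bibitem[WZ2]{WZ2} W. Winter and J. Zacharias, \emph{The nuclear dimension of $C^*$-algebras}, Adv. Math. 224 (2010).

\end{thebibliography}

\end{document}
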